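\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sI}{\mathcal I}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\title{Torsion-free Godeaux surfaces form an irreducible family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the moduli space of complex numerical Godeaux surfaces with trivial torsion group is irreducible of dimension 8. Hence all these surfaces are deformation equivalent to the Barlow surface, and the moduli space of numerical Godeaux surfaces has exactly five components. The proof extends the construction of Schreyer and Stenger to an arbitrary bicanonical base scheme and bounds the number of parameters contributed by special bicanonical fibers.
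\end{abstract}
\tableofcontents

\section*{Introduction}
A numerical Godeaux surface is a minimal surface of general type with $K^2=1$ and $p_g=q=0$. In \cite{SS20}, Schreyer and Stenger treat the \emph{marked} surfaces, for which $|2K|$ has no fixed part and four distinct, enumerated base points. They obtain the canonical ring from the following data.
\begin{description}
\item[Step 1] A line in a fixed complete intersection $Q\subset\PP^{11}$ of four quadrics.
\item[Step 2] A solution of a linear system determined by the line.
\end{description}
General lines give their \emph{dominant family}, an 8-dimensional family of simply connected surfaces. In \cite[Theorems 2.2 and 2.5]{SS22} they read off the torsion fibers and the hyperelliptic fibers from the position of the line. They also find special lines with large solution spaces, and they leave open whether such lines yield further components of the moduli space. We show that they do not, and that the surfaces without a marking yield no further component either.

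\begin{main}
The moduli space of complex numerical Godeaux surfaces with trivial torsion group is irreducible of dimension $8$. In particular, it is the closure of the dominant family.
\end{main}

By Miyaoka \cite{Miy} and Reid \cite{Reid}, the torsion group is cyclic of order at most 5, and each of the orders $3,4,5$ gives one irreducible family of dimension 8. Dias and Rito \cite{DR} proved the same for order 2. Since the Barlow surface \cite{Bar} is simply connected, we obtain the following.

\begin{cor}
Every numerical Godeaux surface with trivial torsion group is deformation equivalent to the Barlow surface, and so is simply connected. The moduli space of all numerical Godeaux surfaces has exactly five irreducible components, each of dimension $8$.
\end{cor}

This number of components was conjectured by Reid; see the introduction of \cite{FR}. For trivial torsion it was known that the Barlow surface and the Craighero--Gattazzo surface each lie on an 8-dimensional component \cite{CL,CP}, and that the latter is simply connected \cite{RTU}.

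The four quadrics turn out to be residue relations on the bicanonical curves. They therefore make sense for every base scheme (Sections \ref{sec1} and \ref{sec2}). In Section \ref{sec3} we determine how the line of a torsion-free surface can meet the special loci. Section \ref{sec4} bounds the number of parameters in Step 1, and Section \ref{sec5} does so for Step 2. As in \cite{DR}, we conclude by comparing with Kuranishi's lower bound for the number of moduli. In the marked case, the quadrics, the special loci and the rank two kernel of the linear system were found by computer in \cite{SS20,SS22}. Those results guided our arguments, which use no computer calculation.

\section{Preliminaries}\label{sec1}
The ground field is $\CC$. We fix the following conventions.
\begin{itemize}
\item $X$ is the canonical model of a numerical Godeaux surface with trivial torsion group.
\item $V=H^0(2K_X)$ and $W=H^0(3K_X)$; their dimensions are 2 and 4.
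\item $Z$ is the base scheme of $|2K_X|$, and $A=H^0(\sO_Z)$.
\item For $0\ne t\in V^*$, the curve $C_t\in|2K_X|$ is defined by $\ker t$, and $L=K_X|_{C_t}$. The section $x\in H^0(L^2)$ is the restriction of any element of $V$ on which $t$ equals 1.
\end{itemize}

\begin{lemma}[{\cite{Miy}, \cite[Lemma 1.10]{CP}; see also \cite[Lemma 2.1]{SS22}}]\label{known}
The pencil $|2K_X|$ has no fixed curve, its general member is integral, and the tricanonical map is birational. For each $t$, the tricanonical map either embeds $C_t$ as a complete intersection of a quadric and a cubic, or makes $C_t$ a finite double cover of a twisted cubic. The first case is the general one.
\end{lemma}

In the second case we call $C_t$ \emph{hyperelliptic}. In the first case the degree of every component of $C_t$ is divisible by 3. We always have $h^0(L)=0$ and $h^0(L^2)=1$.

The scheme $Z$ is a local complete intersection of length 4. By the Koszul complex of $V$, restriction to $Z$ is bijective on $W$ and on $H^0(4K_X)/S^2V$. So $Z$ is embedded in $\PP^3$ and spans it. Its ideal $I$ is generated by a 6-dimensional space $I_2$ of quadrics.

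Choose a trivialization $e$ of $K_X|_Z$. Extend it to the completion $\sO$ of $X$ along $Z$ by requiring $e^3\in W$. Pluricanonical sections then become elements of $\sO$, and restriction identifies $W$ with $A$. As $\sO=\CC[[V]]\otimes W$, every polynomial $G$ on $\PP^3$ has an expansion
\[
G=\sum_n a_n(G),\qquad a_n(G)\in S^nV\otimes A .
\]
The first order term is an $A$-linear map $a=a_1\colon I/I^2\to V\otimes A$. We write $a(t)$ for its value at $t$. Lift $A$ linearly to $H^0(4K_X)$ by $\alpha\mapsto z_\alpha$, and extend $V$-linearly. The Koszul complex gives
\begin{equation}\label{rel}
G=z_{a(G)}+b(G)\quad\text{with } b(G)\in S^3V,\qquad\text{for all } G\in I_2.
\end{equation}

A basis of $V$ normalizes the equation of $C_t$, and hence the isomorphism $L^3\cong\omega_{C_t}$. For $g\in\sO$, let $\Res_t(g/x^n)$ be the sum of the residues along $Z$ of the form $(g/x^n)e^3$ on $C_t$. This is the value at $t$ of the part of degree $n-1$ of the image of $g$ under the Grothendieck trace $\sO\to\CC[[V]]$. So it is a form of degree $n-1$ in $t$. In particular $\tau(g)=\Res_t(g/x)$ is independent of $t$, and $(\alpha,\beta)\mapsto\tau(\alpha\beta)$ is a perfect pairing on $A$. The residue theorem says that
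\begin{equation}\label{res}
\Res_t(G/x^n)=0\qquad\text{for } G\in H^0((2n+3)K_X).
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] For a cubic $F\in I^2$, let $F(a,a)$ be its image under $S^2a\colon I^2/I^3\to S^2V\otimes A$. Then $\tau(F(a,a))=0$.
\item[(ii)] If $C_t$ is not hyperelliptic, then $a(t)\colon I_2\to A$ is surjective.
\item[(iii)] If $y,y'\in W$ are nonzero and $y$ vanishes on a subscheme of $Z$ of length $3$, then $yy'$ is nonzero on every $C_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is \eqref{res} for $n=3$. By \eqref{rel}, a quadric in the kernel of $a(t)$ restricts to a multiple of $x^3$. If $C_t$ lies on only one quadric, this kernel has dimension at most 2, which gives (ii).

Part (iii) is clear for a twisted cubic. Otherwise, if $yy'$ vanishes on $C_t$, the plane $y=0$ meets $C_t$ in a plane cubic. On this cubic $L^2$ has degree 2. So the plane meets $Z$ in length 2, a contradiction.
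\end{proof}

\begin{proposition}\label{curv}
The scheme $Z$ is curvilinear.
\end{proposition}
\begin{proof}
The only other Gorenstein algebra of length 4 is $A=\CC[u,v]/(u^2,v^2)$. In this case there are affine coordinates $u,v,w$ with $I=(u^2,v^2,r)$, where $r=w-uv$. We have $w^3\equiv uv(3r^2+u^2v^2)$ modulo $I^3$, and $\tau(uv)\neq0$. Let $l_1,l_2,l_3\in V$ be the constant terms of $a(u^2),a(v^2),a(r)$. Lemma \ref{basic}(i) gives $l_1l_2+3l_3^2=0$, so these binary linear forms have a common zero $t$. By Lemma \ref{basic}(ii), $C_t$ is hyperelliptic. Then $Z$ lies on a twisted cubic, which is absurd.
\end{proof}

\section{The four quadrics for an arbitrary base scheme}\label{sec2}
By Proposition \ref{curv} we can write $A=\CC[s]/(f)$ with $f$ monic of degree 4. The \emph{type} of $f$ is the list of multiplicities of its roots. Let $\tau_0\colon A\to\CC$ be the coefficient of $s^3$.

A \emph{framing} of $X$ consists of a basis of $V$, an isomorphism $H^0(\sO_Z)\cong\CC[s]/(f)$, a trivialization $e$, and a unit $\rho\in A$ with $\tau=\tau_0(\rho^2\,\cdot)$. It is \emph{normalized} if $\rho=1$. Multiplying $e$ by a unit multiplies $\tau$ by its fifth power, so normalized framings exist. Since $W=A$, the embedding $Z\subset\PP^3$ depends only on $f$.

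\begin{notation}
Let $P$ be the splitting algebra of $f$. It is generated by $s_0,\dots,s_3$ subject to $f(s)=\prod(s-s_i)$. We use the divided differences
\[
\partial_{ij}\phi=\frac{\phi-(ij)\phi}{s_i-s_j}.
\]
The subalgebra $B=\CC[s_0,s_1]$ is free over $A=\CC[s_0]$ with basis $1,s_1,s_1^2$. Let $\pi\colon B\to A$ be the coefficient of $s_1^2$. The symmetric elements of $B$ form the coordinate ring $\sO_H$ of the scheme $H$ of monic quadratic factors of $f$. This is a complete intersection of length 6, and $B=\sO_H\oplus\sO_Hs_0$. The form $\tau_0\pi$ defines a perfect pairing on $B$ and changes sign under $(01)$. Hence $\sO_H^\perp=\sO_H$. The letters $i,j,k,l$ denote distinct elements of $\{0,1,2,3\}$.
\end{notation}

These algebras form vector bundles over the space of quartics. So polynomial identities can be checked when $f$ has simple roots, and in that case we regard the $s_i$ as the roots.

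Put $y(r)=(f(s)-f(r))/(s-r)\in W$, and consider the quadric $Y=y(s_0)y(s_1)\in I_2\otimes\sO_H$. Since $\tau_0(\alpha y(s_i))=\alpha(s_i)$, the tensor $Y$ represents the surjective symmetrization map $S^2A\to\sO_H$. Thus its coefficients span $I_2$. The class of $Y$ in $I/I^2$ is killed by $(s-s_0)(s-s_1)$. So for $\nu\in\Hom_A(I/I^2,A)$, the cubic polynomial $\nu(Y)$ is divisible by $(s-s_2)(s-s_3)$. In other words,
\begin{equation}\label{nu}
\nu(Y)=\partial_{01}\bigl(\nu_{01}\,y(s_0)\bigr)
\end{equation}
for a unique $\nu_{01}=\nu(s_0,s_1)\in B$. This identifies $\Hom_A(I/I^2,A)$ with $B$ as an $A$-module.

For $a\in B$ write $a_{ij}=a(s_i,s_j)$ and
\[
m_{ij}=\frac{a_{ij}}{s_i-s_j},\qquad N_{ij}=m_{ik}m_{il},\qquad q(a)=N_{03}+N_{13}+N_{23}.
\]
The denominators cancel in $q(a)$, which is an element of $\CC[s_3]\cong A$. Its components are the quadratic forms
\[
q_\xi(a)=-\tau_0(\xi\, q(a))=\tau_0\pi\bigl(\xi(s_1)a_{02}a_{03}\bigr),\qquad \xi\in A .
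\]
They define a scheme $Q_f\subset\PP(B)=\PP^{11}$.

Let $X$ be framed and put $\bar a=\rho a\in V\otimes B$. For simple roots we have $y(s_j)=m_{ij}x+\cdots$ at the point $s_i$, and $\tau_0(\alpha)=\sum\alpha(s_i)/f'(s_i)$. Thus the cubic $F=y(s_0)y(s_1)y(s_2)$ lies in $I^2$ and satisfies $\tau_0(F(a,a))=q(a)$, and the same then holds for every $f$. Lemma \ref{basic}(i) gives
\[
q(\bar a)=0.
\]
For simple roots these are, up to scaling the variables, the four quadrics of \cite{SS20}.

\begin{example}\label{ex22}
Let $f=(s-p)^2(s-p')^2$ with $p\ne p'$. With $\epsilon^2=\epsilon'^2=0$, put
\[
a(p+\epsilon,p-\epsilon)=c_0+c_1\epsilon,\qquad
m(p+\epsilon,p'+\epsilon')=u_0+u_1\epsilon+u_2\epsilon'+u_3\epsilon\epsilon'.
\]
Define $c_i',u_i'$ by exchanging $(p,\epsilon)$ and $(p',\epsilon')$. Evaluating $q$ at $(p+\epsilon,p-\epsilon,p'+\epsilon')$ gives
\begin{equation}\label{eq22}
c_0u_1+c_1u_0+u_0'^2=0,\qquad c_0u_3+c_1u_2+2u_0'u_1'=0.
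\end{equation}
The other two equations arise by exchanging primed and unprimed letters.
\end{example}

\begin{example}\label{ex4}
Let $f=s^4$ and $a=\sum_{i=0}^3(\alpha_i+\beta_is_1+\zeta_is_1^2)s_0^i$. From $s_2+s_3=-s_0-s_1$, $s_2s_3=s_0^2+s_0s_1+s_1^2$ and $\pi(s_1^3)=-s_0$ we get
\begin{align*}
q_{s^3}&=\alpha_0(\beta_1+\zeta_0-2\alpha_2)-\alpha_1^2+\alpha_1\beta_0-\beta_0^2,\\
q_{s^2}&=\alpha_0(2\alpha_3-\zeta_1)+\alpha_1(2\alpha_2-\zeta_0)+\beta_0\zeta_0,\\
q_{s}&=\alpha_0(\zeta_2-\beta_3)+\alpha_1(\zeta_1-\beta_2)+\alpha_2(\zeta_0-\beta_1)-\alpha_3\beta_0-\zeta_0^2,\\
q_1&=-\sum_{i=0}^3\alpha_i\zeta_{3-i}+2\beta_0\beta_3+2\beta_1\beta_2-\sum_{i=0}^2\beta_i\zeta_{2-i}+2\zeta_0\zeta_1 .
\end{align*}
\end{example}

\begin{proposition}\label{Q}
For every $f$, the scheme $Q_f$ is an integral complete intersection of dimension $7$. The lines through its general point form a family of dimension $2$. Moreover $\det q_\xi$ is a nonzero constant times $\Nm(\xi)^3$, and $q_{s-p}$ has rank at least $9$ for every root $p$.
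\end{proposition}
\begin{proof}
Let $f=s^4$. Then $q_1$ is nondegenerate and $q_s$ has rank 9. On $\alpha_0\ne0$ the equations can be solved for $\alpha_2,\alpha_3,\beta_3,\zeta_3$ in turn. The lines through the point $a=1$ correspond to the zeros of $q$ on the 7-dimensional space
\[
\alpha_0=\zeta_3=0,\quad 2\alpha_2=\beta_1+\zeta_0,\quad 2\alpha_3=\zeta_1,\quad \beta_3=\zeta_2 .
\]
Where $\alpha_1\ne0$, the four equations determine in turn $\beta_0$ (up to two choices, both different from $\alpha_1$), $\beta_1$, $\beta_2$ and $\zeta_2$. Where $\alpha_1=0$, they give $\beta_0=0$ and the two coprime equations $\beta_1^2+\zeta_0^2=0$ and $(2\beta_1-\zeta_0)\beta_2+\zeta_1(\cdots)=0$. So the quadrics form a regular sequence on this space, and hence also on the hyperplane $\alpha_0=0$. This proves the first two assertions for $s^4$.

Translation and scaling of $s$ degenerate any pair $(f,p)$ isotrivially to $(s^4,0)$. By semicontinuity, the first two assertions, the bound on the rank and the nondegeneracy of $q_1$ hold for all $f$. For simple roots, $q_\xi$ is a sum of four ternary forms, with determinants proportional to $\prod_{j\ne i}\xi(s_j)$. Thus $\det q_\xi=\Nm(\xi)^3\det q_1$.
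\end{proof}

In particular the $Q_f$ form a flat family. So identities on $Q_f$ can also be checked for simple roots.

\section{Special bicanonical fibers}\label{sec3}
In this section $X$ has an arbitrary framing and we write $a$ for $\bar a$. This does not affect the kernel or the surjectivity of $a(t)$. For a root $p$ of $f$ put $A_p=\CC[s]/(y(p))$. Let $H_p\subset H$ be the subscheme $(s_0-p)(s_1-p)=0$. It parametrizes the factors $(s-p)(s-r)$ and is isomorphic to $\operatorname{Spec}A_p$.

\begin{lemma}\label{column}
Let $p$ be a root of $f$ and $t\ne0$.
\begin{enumerate}
\item[(i)] The form $b(t)$ is injective on $\ker a(t)\cap y(p)W$. So this space has dimension at most $1$.
\item[(ii)] If $(s-p)(s-r)$ divides $f$, then $a(y(p)y(r))\in V\otimes A$ is nonzero.
\item[(iii)] The element $a(t)(s,p)$ of $A_p$ is nonzero.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{rel} and Lemma \ref{basic}(iii). It implies (ii), because the binary cubic $b(y(p)y(r))$ has a zero.

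If (iii) fails, then $a(t)=(s_1-p)c(s_0,s_1)$ for some $c$. Setting $s_0=p$ in $q(a(t))=0$ gives $c(p,s_1)c(p,s_2)=0$. This says that multiplication by $c(p,\cdot)$ on $A_p$ has zero adjugate, so it has rank at most 1. Thus $c(p,\cdot)$ vanishes on a subscheme of length 2. By \eqref{nu} we have $a(t)(y(p)y(r))=-c(p,r)y(p)$. We obtain two independent elements of $\ker a(t)\cap y(p)W$, contrary to (i).
\end{proof}

By (iii), $a$ parametrizes a line in $Q_f$. For any $a\in B$ define
\[
a^\dagger\colon\sO_H\to A,\qquad \mu\mapsto\pi(\mu\, a_{10}).
\]

\begin{proposition}\label{dagger}
If $C_t$ is not hyperelliptic, then $a(t)^\dagger$ is surjective.
\end{proposition}
\begin{proof}
Write $a$ for $a(t)$, and suppose that $\alpha\neq0$ is $\tau_0$-orthogonal to the image. Since $\sO_H^\perp=\sO_H$, the element $\alpha(s_1)a_{01}$ is symmetric. If $\alpha$ is a unit, then $a_{01}/\alpha(s_0)$ is symmetric too. Then $\tau_0(\alpha^{-1}a(Y))=0$ by \eqref{nu}, contrary to Lemma \ref{basic}(ii).

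So $\alpha$ is a unit times $f_1$, where $f=f_1f_2$ with monic nonconstant factors. Multiplying $\partial_{01}(\alpha(s_1)a_{01})=0$ by $f_2(s_0)$ gives
\[
f_2(s_0)\,\partial_{01}(f_1(s_0))\,a_{01}=0.
\]
Let $Z_i$ be the scheme $f_i=0$. The form $\phi\mapsto\tau_0\pi(f_2(s_0)\partial_{01}(f_1(s_0))\phi)$ is the product of the standard residue forms of $Z_1$ and $Z_2$, as one sees for simple roots. Hence $a$ vanishes on $Z_1\times Z_2$.

If $\deg f_1=1$, then $a\in f_1(s_0)B$, contrary to Lemma \ref{basic}(ii). If $\deg f_1=3$, we contradict Lemma \ref{column}(iii).

Let $\deg f_1=2$, and let $\Lambda$ be the line spanned by $Z_1$. The quadrics through $\Lambda$ form a hyperplane $J\subset I_2$. Every $a$ vanishing on $Z_1\times Z_2$ maps $J$ into $f_1A$. Indeed, this is clear for simple roots, and both $J$ and the space of such $a$ form vector bundles over the space of pairs $(f_1,f_2)$. Take $G_0\in I_2\setminus J$. As $a$ is surjective, $a(G_0)$ is a unit on $Z_1$. A cubic through $C_t$ equals $lG_0$ modulo $JW$, with $l$ linear, and it is killed by $a$. So $l$ vanishes on $Z_1$, hence on $\Lambda$. It follows that $C_t$ contains the line $\Lambda$, which is impossible.
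\end{proof}

\subsection{Hyperelliptic fibers}
\begin{proposition}\label{hyp}
If $C_t$ is hyperelliptic, there are a generator $\psi$ of $A$, a unit $\eta\in A$, an element $\kappa\in A$ and constants $l_0,l_1$ with
\[
a(t)=\frac{\kappa(s_0)\eta(s_1)}{\partial_{01}\psi(s_0)},\qquad \frac{\kappa^2}{\eta}=l_0+l_1\psi .
\]
If $\kappa^2=0$, then $f=g^2$ has type $(2,2)$ and $a(t)$ is a unit times $g(s_0)$.
\end{proposition}
We call the fiber \emph{degenerate} if $\kappa^2=0$. This does not depend on $e$, because the image of $a(t)$ generates the ideal $(\kappa)$.
\begin{proof}
Let $\psi$ be an affine coordinate on the twisted cubic which is finite on $Z$. Put $\psi_i=\psi(s_i)$ and $\tilde f(\psi)=\prod(\psi-\psi_i)$. Near $Z$, the space $W$ consists of a fixed unit times the polynomials of degree at most 3 in $\psi$. Both $y(s_0)$ and $\tilde f(\psi)/(\psi-\psi_0)$ generate the annihilator of the diagonal ideal in $A\otimes A$. So $y(s_0)$ corresponds to $\eta(s_0)\tilde f(\psi)/(\psi-\psi_0)$ for a unit $\eta$. Hence
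\[
a(t)(Y)=\eta(s_0)\eta(s_1)\,\kappa'(s)\,(\psi-\psi_2)(\psi-\psi_3)
\]
for some $\kappa'\in A$. This gives the first formula, since $\prod_{j\ne0}\partial_{0j}\psi(s_0)$ is a unit of $\CC[s_0]$. Consequently
\begin{equation}\label{Nhyp}
N_{i3}=\frac{\Nm(\eta)}{\eta(s_3)}\cdot\frac{(\kappa^2/\eta)(s_i)}{(\psi_i-\psi_j)(\psi_i-\psi_k)} .
\end{equation}
Write $\kappa^2/\eta=\sum_{n=0}^3l_n\psi^n$. Then $q=0$ reads $l_2+l_3(\psi_0+\psi_1+\psi_2)=0$, so $l_2=l_3=0$.

By Lemma \ref{column}(iii), $\kappa$ vanishes on a scheme of length at most 2. So $\kappa^2=0$ forces $f=g^2$ and $(\kappa)=(g)$. Suppose that $f=s^4$. In Example \ref{ex4}, the forms $\alpha_0,\alpha_1,\beta_0,\beta_1,\zeta_0$ then vanish at $t$, while $\alpha_2$ does not. Differentiate $q_{s^3}$ and $q_{s^2}$ along the line at $t$. This shows that $\alpha_0$ and $\alpha_1$ vanish identically, and then so does $\beta_0$. Thus $a(y(0)^2)=0$, contrary to Lemma \ref{column}(ii).
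\end{proof}

\subsection{Fibers on which \texorpdfstring{$x^3$}{x3} is a product of linear forms}
Let $\Gamma\subset H\times\PP^1$ be the zero scheme of $a(Y)$. Equivalently, it is the zero scheme of $a_{01}$, viewed as a section of the rank two bundle $B\otimes\sO(1)$. Let $n$ be its length.

\begin{theorem}\label{Gamma}
The scheme $\Gamma$ embeds in $H$, and $b(Y)$ is invertible on $\Gamma$. We have $n\le4$, and $n\le3$ if $f$ has type $(1,1,1,1)$ or $(2,1,1)$. The map $A\to H^0(\sO_\Gamma)$, $\lambda\mapsto\partial_{23}\lambda(s_2)$, has rank $\min(n,3)$.
\end{theorem}
\begin{proof}
The equations of $\Gamma$ are linear in $t$. So the first sentence follows from Lemma \ref{column}(i) and (ii). The rest depends on the following claim.

\smallskip
\emph{For each root $p$, the scheme $\Gamma\cap H_p$ has length at most $2$. If equality holds, then $a(p',p)=0$ in $V$ for a point $p'$ of $\operatorname{Spec}A_p$ whose residual scheme is isomorphic to $\Gamma\cap H_p$.}
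\smallskip

By Lemma \ref{column}(i), $\Gamma\cap H_p$ embeds in $\PP^1$. By Lemma \ref{column}(iii), the map $t\mapsto a(t)(s,p)$ embeds $\PP^1$ as a line in $\PP(A_p)$. Let $\Sigma\subset\PP(A_p)$ be the scheme of quadratic factors of $y(p)$. It has length 3 and is not collinear. A subscheme of length 2 spans the line of multiples of $s-p'$, where $p'$ is the residual point. So it is enough to show that $\Gamma\cap H_p$ maps into $\Sigma$.

Take a point of $\Gamma\cap H_p$ with values in a local Artinian ring $R$. Over $R$ we have $f=(s-p)(s-r)h$, and
\[
a(t)(s,p)=(s-r)g,\qquad a(t)(s,r)=(s-p)g'
\]
with $g,g'\in R[s]/(h)$. The equation $q=0$, evaluated at $(p,r,s)$, says that $gg'=0$. By Lemma \ref{column}(iii), $g$ and $g'$ are nonzero modulo the maximal ideal of $R$. So $g'$ is part of an $R$-basis, and $\Nm(g)=0$. It follows that $g$ is a unit times a monic linear factor of $h$. This proves the claim.

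\smallskip
\emph{The rank.} The functions $\partial_{23}s_2^2$ and $\partial_{23}s_2^3$ embed $H$ in an affine plane, and the $\partial_{23}\lambda(s_2)$ are the affine linear functions. By the claim, it suffices to show that a line meets $H$ in length at most 2 or in some $H_p$. The intersection is the scheme of factors $h=(s-s_2)(s-s_3)$ of $f$ modulo which $\lambda$ is constant. We may take $\lambda$ monic.

If $\deg\lambda=2$, then $h=\lambda-c$, and the constant term of $f$ modulo $h$ is a monic quadratic polynomial in $c$. If $\deg\lambda=3$, then $h=(\lambda(s)-\lambda(r))/(s-r)$. Write $f=(s-p)(\lambda-\lambda(p))+g$ with $g=g_2s^2+g_1s+g_0$. The remainder of $f$ modulo $h$ has the value $g(p)-g_2h(p)$ at $p$. If $g_2\ne0$, this has degree 2 in $r$. If $g_2=0$ and the intersection is nonempty, then $f=(s-p)(\lambda-c)$, and the intersection is $H_p$.

\smallskip
\emph{The length.} Suppose $n\ge5$. Then the ideal of $\Gamma$ lies in the socle of $\sO_H$ at one point. Let $r$ be a root of $(s-s_2)(s-s_3)$ at this point. The ideal of $H_r$ is isomorphic to $\sO_H/((s_2-r)(s_3-r))$, so it is nonzero at this point and contains the socle. Thus $H_r\subset\Gamma$, contrary to the claim.

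Suppose $n=4$ and $f=(s-p)^2(s-r)(s-r')$. The points $pp,\ rr',\ pr,\ pr'$ of $H$ have lengths $1,1,2,2$. By the claim, $\Gamma$ must consist of the two double points. The claim then gives $a(r',r)=a(r,r')=0$, contrary to Lemma \ref{column}(ii).

Suppose $n=4$ and the roots are simple. Then every $\Gamma\cap H_p$ has length 2, so every column of $(m_{ij})$ has an entry which is zero in $V$. If two such entries lie in one row, this row vanishes at some $t$, and $C_t$ is hyperelliptic. By Proposition \ref{hyp}, no entry of another row vanishes at $t$. This is impossible, as one row meets only three columns. So the zero entries form a permutation without fixed points. By Lemma \ref{column}(ii) it is a 4-cycle, say $m_{01}=m_{12}=m_{23}=m_{30}=0$. Now $q=0$ gives $m_{20}m_{21}=0$, a second zero in one row.
\end{proof}

\section{Families of lines}\label{sec4}
Let $\sL_f=\{a\in V\otimes B: q(a)=0\}$. A family of lines of dimension $d$ corresponds to a subset of $\sL_f$ of dimension $d+4$.

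We use a theorem of B. Segre \cite{Seg}; see also \cite{Rog}. \emph{The lines on an irreducible projective variety of dimension $r$ form a family of dimension at most $2r-2$, with equality only for a linear space. If the dimension is $2r-3$, then the variety is a quadric in $\PP^{r+1}$ or is swept out by a one-parameter family of spaces $\PP^{r-1}$.}

\begin{proposition}\label{lines}
Consider an irreducible family of framed surfaces with fixed $f$, and let $d$ be the dimension of its image in $\sL_f$ under $\bar a$. Then $d\le13$, and $d\le12$ unless $f$ has type $(4)$. If all members have a degenerate fiber, then $d\le11$.
\end{proposition}
\begin{proof}
Suppose $d\ge13$, so that the lines form a family of dimension at least 9. By Proposition \ref{Q} they do not cover $Q_f$. Hence they sweep out a variety $S$ of dimension 6. As $q_1$ is nondegenerate, $Q_f$ contains no $\PP^6$. Thus $d=13$.

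If $S$ is a quadric, then a 3-dimensional space of forms $q_\xi$ vanishes on its span $\PP^7$. These forms have rank at most 8. The corresponding $\xi$ are non-units, so they form a maximal ideal $(s-p)$. This contradicts Proposition \ref{Q}.

So $S$ is swept out by spaces $\PP^5$. Its tangent space $\PP^6$ at a general point meets $Q_f$ in a proper intersection of quadrics which contains a hyperplane. All 5-dimensional components of this intersection are therefore linear. The lines of our family through the point sweep out such components. Hence the general line of the family lies in a $\PP^5\subset Q_f$, and then every line of the family does.

A common isotropic space of dimension 6 makes $\det q_\xi$ a square. So $f$ has type $(2,2)$ or $(4)$. For type $(2,2)$, restrict the coordinates of Example \ref{ex22} to this space. The six coordinates in the second equation of \eqref{eq22} span a space $E$ of dimension at most 3. Likewise the other six span a space $E'$ of dimension at most 3. So the sum $E+E'$ is direct. The $S^2E$-component of the first equation gives $u_0'=0$, and similarly $u_0=0$. This contradicts Lemma \ref{column}(ii).

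Finally, let $C_t$ be degenerate. Then $c_0,u_0,u_2,c_0',u_0',u_2'$ vanish at $t$, while $c_1,u_1,c_1',u_1'$ do not. Differentiating the first equation of \eqref{eq22} at $t$ shows that $c_0=0$ if and only if $u_0=0$. In that case $u_0'=0$ as well, which is excluded. By symmetry,
\begin{equation}\label{nonzero}
c_0,\ u_0,\ c_0',\ u_0'\ \text{ are nonzero in }V.
\end{equation}
So the equations determine $u_1,u_1',u_3,u_3'$ from the six proportional forms, which depend on 7 parameters, and from $c_1,c_1'$. Thus $d\le 11$.
\end{proof}

\begin{proposition}\label{irred}
If $f$ has simple roots, then $\sL_f$ is irreducible of dimension $12$. At its general point the twelve forms $m_{ij}\in V$ are pairwise linearly independent.
\end{proposition}
\begin{proof}
Let $\sI\subset(\PP^2)^4\times(\PP^1)^{12}$ consist of the nonzero symmetric bilinear forms $\sigma_j$ on $V$ and the nonzero vectors $n_{ij}\in V$, all up to scalars, such that $\sigma_j(n_{ik},n_{il})=0$. Every component of $\sI$ has dimension at least 8. We first show that $\sI$ is irreducible.

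The conditions on row $i$ of $(n_{ij})$ involve only the triple $\sigma_j,\sigma_k,\sigma_l$. Their solution set has dimension at most 1. If three, two or one of the points move in it, then respectively:
\begin{enumerate}
\item[(a)] the three forms are nondegenerate, and the involutions of $\PP^1$ which they define have trivial product;
\item[(b)] two of the forms are equal and degenerate;
\item[(c)] two of the forms are degenerate, and their kernels are orthogonal for the third.
\end{enumerate}
Call such a triple exceptional. Each condition has codimension 3, so the locus in $(\PP^2)^4$ with an exceptional triple has dimension 5. A triple containing a general form is exceptional only if the other two are as in (b). So the locus with at least three exceptional triples has dimension at most 4.

Suppose all four triples are exceptional. They cannot all be of type (a), and none contains exactly one degenerate form. So at least three forms are degenerate. If exactly three are, then the fourth form and one kernel determine the other kernels up to finitely many choices. If all four are, then two of them coincide. So this locus has dimension at most 3. Altogether, the part of $\sI$ over any proper closed subset of $(\PP^2)^4$ has dimension at most 7.

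Over a general point, row $i$ is determined by one of the two fixed points of the product of three involutions. Write the $\sigma_j$ as traceless matrices. Then $\sI$ is generically obtained by adjoining square roots of
\[
\Delta_i=\tr(\sigma_j\sigma_k\sigma_l)^2-4\det\sigma_j\det\sigma_k\det\sigma_l .
\]
Setting $\sigma_k=\sigma_l$ shows that $\Delta_i$ is generically a nondegenerate quadratic form in each variable. So a factorization would have a factor depending on a single $\sigma_j$. By the same specialization this factor would be $\det\sigma_j$, which does not divide $\Delta_i$. Thus the $\Delta_i$ are distinct irreducible polynomials, and $\sI$ is irreducible of dimension 8.

At the general point of $\sI$ the twelve points $n_{ij}$ are distinct. For different rows this follows from the action of the Galois group $(\mathbb Z/2)^4$. A coincidence within a row would give a common fixed point of some $\sigma_j$ and $\sigma_k\sigma_l$.

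Now let $\sL'$ be a component of $\sL_f$. It has dimension at least $24-12=12$. On a dense open subset, suppose that $z$ of the $m_{ij}$ and $z'$ of the $N_{ij}$ vanish, and that column $j$ of $N$ spans a space of dimension $r_j\le2$. Clearly $z'\le2z$. Consider the pairs consisting of such an $m$ and a point of $\sI$ with $m_{ij}\in\CC n_{ij}$.

The fiber over $m$ is nonempty. Indeed, choose the same $n_{ij}$ for all zero entries; then the three products $n_{ik}n_{il}$ in each column are linearly dependent. This fiber is cut out by $z'$ equations in a variety of dimension $z+\sum(2-r_j)$. The fiber over a point of $\sI$ has dimension at most $12-z-\sum r_j$. Indeed, the nonzero $N_{ij}$ are multiplicatively independent monomials in $12-z$ scalars, and they satisfy $\sum r_j$ independent linear equations. If $\sI'$ is the image of the pairs in $\sI$, we obtain
\[
12\le\dim\sL'\le\dim\sI'+4+z'-2z .
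\]
Hence $\sI'$ is dense and $z'=2z$. By density, each column of $N$ is zero or has no zero entry. Since $z'=2z$, each row of $N$ has 0 or 2 zero entries. Together these conditions force $z=0$.

The fiber over a general point of $\sI$ is now a torsor under the group of all $(c_{ij})\in(\CC^*)^{12}$ for which $c_{ik}c_{il}$ depends only on $j$. These products determine each row up to sign. Therefore the group consists of the elements $c_{ij}=c\,c_ic_j^2$, and it is connected. So $\sL'$ is unique.
\end{proof}

\section{Surfaces with the same line}\label{sec5}
\subsection{The linear equations}
Let $X$ have a normalized framing. Let $X'$ be a framed surface with the same $f$ and with $\bar a'=a$, and let $\rho$ be the unit in its framing. We also allow $X'$ to be a first order deformation of $X$; then we work over the dual numbers.

\begin{proposition}\label{compare}
The pair $X,X'$ defines an element $D\in V\otimes A$ and a linear map $v\colon A\to S^2V\otimes A$. The element $\chi=\partial_{23}\bigl(v(y(s_0))(s_2)\bigr)$ of $S^2V\otimes B$ satisfies
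\begin{equation}\label{one}
\pi(\chi)=0,\qquad \partial_{01}(a_{01}\chi)+b'(Y)\,\partial_{23}(\rho(s_2)^3)=0.
\end{equation}
Suppose that $\rho=1$. If $\chi=0$, then $C_t'=C_t$ in $\PP^3$ for general $t$. If $f$ has simple roots, then $v_{ij}=v(y(s_j))(s_i)$ and $D_i=D(s_i)$ satisfy
\begin{equation}\label{two}
m_{ik}(v_{ij}-v_{kj})+m_{jk}(v_{ji}-v_{ki})+D_im_{ji}m_{ik}+D_jm_{ij}m_{jk}-D_km_{ik}m_{jk}=0 .
\end{equation}
\end{proposition}
\begin{proof}
Regard $\rho$ as an element of $W$, and put $u=\rho(1+D/3)\in\sO'$ with $D\in V\otimes W$. Since $\tau'$ is nondegenerate, there is a unique $D$ such that
\[
\Res'_t\bigl(w/(ux^2)\bigr)=\Res_t(w/x^2)\qquad\text{for all } w\in W\text{ and all }t.
\]
We expand in the parameters $\sigma=x$ on $X$ and $\sigma=x/u$ on $X'$, where $x$ runs through $V$. From now on $a_n'$ refers to this expansion. Then $a_1'=a_1$. By the choice of $D$ and $\rho$, the two functionals $g\mapsto\Res_t(g/x^3)$ agree on expansions without constant term.

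Suppose the expansions of $I_2$ agree in orders less than $n$. Then the multiplication tables of $\sO$ and $\sO'$ agree in these orders, so $a_n'-a_n$ is an $A$-linear map on $I/I^2$. For $n=2$, formula \eqref{res} gives $\tau((a_2'-a_2)(G))=0$ for all cubics $G\in I$. These cubics surject onto $I/I^2$. Hence $a_2'=a_2$, and $\nu=a_3'-a_3$ is $A$-linear.

Put $\tilde z_\alpha=u\,z'_{\alpha/\rho}$. On $C_t$ and $C_t'$, relation \eqref{rel} reads
\[
G=\sigma z_{a(G)}+b(G)\sigma^3,\qquad G=\sigma\tilde z_{a(G)}+b'(G)u^3\sigma^3 .
\]
As $a(t)$ is surjective for general $t$, the expansions of $\tilde z_\alpha$ and $z_\alpha$ agree in orders 0 and 1. Let $v(\alpha)$ be their difference in order 2. Then on $I_2$ we have
\begin{equation}\label{third}
\nu=v\circ a+\rho^3b'-b .
\end{equation}
Evaluate this on $Y$, set $s=s_2$ and apply $\partial_{23}$. By \eqref{nu} we get the second equation of \eqref{one}. Modulo $y(s_0)$, the polynomial $v(y(s_0))$ has degree at most 2 in $s$. So $\chi$ has degree at most 1 in $s_2+s_3$, hence in $s_1$. This is the first equation.

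Let $\rho=1$ and $\chi=0$, and fix a general $t$. Then $v(y(s_0))$ is constant in $s$ modulo $y(s_0)$. So $v$ is the sum of a map $A\to\CC$ and multiplication by some $\alpha\in A$. By \eqref{third}, the $A$-linear map $\nu-\alpha a$ takes constant values on $I_2$, so it is zero by \eqref{nu}. After replacing $\sigma$ by $\sigma+\alpha\sigma^3$ on $C_t'$, the expansions agree up to order 3. Thus the divisors $4Z$ on $C_t$ and $C_t'$ are the same subscheme of $\PP^3$. Since $L^9(-4Z)=L$ has no sections, the cubics through this subscheme cut out each of the two curves.

For \eqref{two}, let $G=z_{y(s_i)}z_{y(s_j)}y(s_k)$, and define $\tilde G$ in the same way from $\tilde z$. Both vanish to order 2. Write $G_n$ and $\tilde G_n$ for their terms of order $n$. Formula \eqref{res} with $n=4$, applied on both surfaces, gives
\[
\tau(\tilde G_3-G_3-DG_2)=0 .
\]
Formula \eqref{res} for $y(s_i)z_{y(s_j)}$ shows that $z_{y(s_j)}=-m_{ji}x+\cdots$ at $s_i$. So the point $s_i$ contributes $m_{ik}v_{ij}+D_im_{ji}m_{ik}$, and $s_j$ contributes symmetrically. The point $s_k$ contributes $-m_{ik}v_{kj}-m_{jk}v_{ki}-D_km_{ik}m_{jk}$, and $s_l$ contributes 0.
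\end{proof}

For $\rho=1$ the pair $(D,\chi)$ does not depend on the lifts $z,z'$, and for first order deformations it depends linearly on the deformation.

\subsection{Two syzygies}
Let $R\subset P$ be the cubic resolvent algebra, that is, the ring of invariants of the stabilizer of the pairing $01|23$. It has the basis $1,\theta,\theta^2$, where $\theta=s_0s_1+s_2s_3$, and it does not depend on the choice of the generator $s$ of $A$. For $\gamma\in R$, let $\gamma_{ij}=\gamma_{kl}$ be the conjugate belonging to $ij|kl$. For $a\in B$ with $q(a)=0$, put
\[
\mu_\gamma=\frac{(\gamma_{03}-\gamma_{01})m_{02}m_{13}-(\gamma_{02}-\gamma_{01})m_{03}m_{12}}{(s_0-s_1)(s_2-s_3)},\qquad
D_\gamma(s_3)=\sum_{i\ne3}\gamma_{i3}N_{i3}.
\]
The denominators cancel in $D_\gamma$, as they do in $q$. They also cancel in $\mu_\gamma$, because $(s_0-s_2)(s_1-s_3)$ divides $\gamma_{03}-\gamma_{01}$ and the numerator alternates under $(01)$ and $(23)$. So $\mu_\gamma\in\sO_H$ and $D_\gamma\in A$. Both depend only on the class of $\gamma$ in $R/\CC$.

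\begin{lemma}\label{syz}
\begin{enumerate}
\item[(i)] For simple roots, $\chi=\mu_\gamma a_{10}$ and $D=D_\gamma$ come from a solution of \eqref{two}.
\item[(ii)] If $a^\dagger$ is surjective, then $\gamma\mapsto\mu_\gamma$ is an isomorphism $R/\CC\to\ker a^\dagger$.
\item[(iii)] If $a$ belongs to a nondegenerate hyperelliptic fiber, then $\gamma\mapsto D_\gamma$ is injective on $R/\CC$.
\item[(iv)] If $X$ has a degenerate fiber, then $\gamma\mapsto D_\gamma$ is injective on $R/\CC$ at the general point of its line.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $M_i=m_{ij}m_{ik}m_{il}$ and $v_{ki}=\gamma_{ki}M_i-D_km_{ik}$. Using $\sum_iN_{ij}=0$ we find
\[
v_{20}=\gamma_{01}M_0-(\gamma_{03}-\gamma_{01})m_{02}N_{12},
\]
and similarly for $v_{30}$. Thus $v_{20}-v_{30}=(s_2-s_3)\mu_\gamma a_{10}$. The left side of \eqref{two} is $m_{ik}m_{jk}$ times
\[
(\gamma_{ij}-\gamma_{jk})N_{jk}+(\gamma_{ij}-\gamma_{ik})N_{ik}+D_k=\gamma_{ij}(N_{ik}+N_{jk}+N_{lk})=0 .
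\]

(ii) The formula for $v_{20}-v_{30}$ gives $\pi(\mu_\gamma a_{10})=0$, as in \eqref{one}. So $\mu_\gamma\in\ker a^\dagger$ for all $f$. Choose bases of $\sO_H$ and $A$ consisting of homogeneous polynomials, of degrees $0,1,2,2,3,4$ and $0,1,2,3$. We compare $\mu_\theta\wedge\mu_{\theta^2}$ with the vector of maximal minors of $a^\dagger$.

For simple roots, use the bases of idempotents. Up to scaling rows and columns, $a^\dagger$ has the entry $m_{ji}$ in row $i$ and column $\{i,j\}$, and zeros elsewhere. In both vectors, the coordinate belonging to $\{0,1\},\{2,3\}$ is a nonzero function of the roots times
\[
m_{03}m_{12}m_{20}m_{31}-m_{02}m_{13}m_{21}m_{30}.
\]
This is not identically zero on $Q_f$. Indeed, the ratio of its two terms is
\[
\frac{N_{02}N_{13}N_{21}N_{30}}{N_{03}N_{12}N_{20}N_{31}},
\]
and any nonzero values $N_{ij}$ with zero column sums occur. Hence the two vectors differ by a function of $f$ which is a unit off the discriminant.

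This function is homogeneous of degree 0 in the roots. Indeed, $\mu_\theta\wedge\mu_{\theta^2}$ has degree $-2$. The map $a^\dagger$ has degree $-2$, so its vector of minors has degree $-8+12-6=-2$. The function is therefore a nonzero constant. The resulting identity extends to all $f$ and proves (ii).

(iii) By \eqref{Nhyp} we may use $\psi$ as the generator $s$ and ignore a unit factor. Translate so that $f=s^4+f_2s^2+f_1s+f_0$. Then $\theta\equiv(s_0+s_1)^2$ modulo constants. For $r=s_3$, the three elements $s_i+r$ are the roots of $w^3-2rw^2+(2r^2+f_2)w+f_1$. So the second divided differences of $w^2,w^3,w^4,w^5$ at these roots are
\[
1,\qquad 2r,\qquad 2r^2-f_2,\qquad -4f_2r-f_1 .
\]
Apply this to $w^2$ and $w^4$ times $l_0-l_1r+l_1w$. The two values of $D_\gamma$ are
\[
l_0+l_1r\qquad\text{and}\qquad 2l_0r^2-2l_1r^3+(\text{terms of degree}\le1).
\]
They are independent, because $(l_0,l_1)\neq0$.

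(iv) Use Example \ref{ex22}. Let $\gamma$ be the idempotent of the pairing $pp|p'p'$. Let $\gamma'$ be zero on this pairing and $\epsilon\epsilon'$ on the pair $(p+\epsilon,p'+\epsilon')$. At $p'+\epsilon'$ we get $D_\gamma=(u_0'-u_1'\epsilon')^2$ and $D_{\gamma'}=c_0u_0\epsilon'$. Now apply \eqref{nonzero}.
\end{proof}

\subsection{The dimension of the solution space}
A normalized framed surface is determined, up to finitely many choices, by $a$ and the curves $C_t\subset\PP^3$ for general $t$. Indeed, the curves sweep out the tricanonical model. So they determine $X$, and they determine the framing up to a finite ambiguity and two scalars. Scaling the basis of $V$ by $\alpha$ and $e$ by $\beta$ multiplies $a$ by $\beta^2/\alpha$ and $\tau$ by $\beta^5/\alpha^2$. So the scalars are determined as well.

Let $T$ be a smooth irreducible variety parametrizing normalized framed surfaces with fixed $f$, each occurring finitely often. Let $X$ be a general member. Let $U$ be the kernel at $X$ of the differential of $a\colon T\to\sL_f$. By generic smoothness, the preceding paragraph and Proposition \ref{compare}, the map $\chi$ is injective on $U$.

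\begin{lemma}\label{gamma}
For every vector in $U$ there is a rational function $\gamma(t)$ with values in $R/\CC$, homogeneous of degree $-1$, such that $\chi=\mu_\gamma a_{10}$ and $D=D_\gamma$.
\end{lemma}
\begin{proof}
For general $t$, the element $a(t)$ vanishes at no point of $H$, and $a(t)^\dagger$ is surjective. By Lemma \ref{syz}(ii), the solutions of \eqref{one} with $\rho=1$ at $t$ are then exactly the $\mu_\gamma a_{10}$. This defines $\gamma$. It remains to show that $D(t)=D_{\gamma(t)}$.

This is a statement about first order deformations of the curve $C_t$. The constructions of $a$, $D$ and $\chi$, the equation $q(a)=0$ and Proposition \ref{compare} apply unchanged to a single curve $(C,L,x)$ near $C_t$, with $V=\CC x$. Consider the deformation space of this curve together with a normalized framing, where $f$ may vary. The curve is an integral local complete intersection of geometric genus at least 2. So its own deformation space is smooth of dimension 9. The cube root $L$ of $\omega_C$ extends uniquely, and $x$ extends because $h^1(L^2)=0$. The scale of $x$ and the generator $s$ give $1+4$ further parameters. So our space is smooth of dimension 14.

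Let $\Phi$ be its map to the 12-dimensional variety of pairs $(f,a)$ with $q(a)=0$. The kernel of $d\Phi$ has dimension at least 2 everywhere. The map $\chi$ is injective on this kernel: if $\chi=0$, then $C\subset\PP^3$ and $L=\omega_C(-Z)$ are constant, and $a$ and $\tau$ fix the remaining scalars. So near our point, $\ker d\Phi$ is a rank two bundle, identified with $R/\CC$ by $\chi=\mu_\gamma a_{10}$. In particular $\Phi$ has rank 12.

By continuity it suffices to prove $D=D_\gamma$ when $f$ has simple roots and $a$ is general. There \eqref{two} determines $D$ from $\chi$. Indeed, the three equations with indices $0,1,2$ determine $D_0,D_1,D_2$ at the point of $Q_f$ where $m_{01}=m_{12}=m_{20}=1$ and all other entries are 0. So they do at the general point, and likewise for the other triples. Now use Lemma \ref{syz}(i).
\end{proof}

\begin{theorem}\label{fiber}
If $X$ has no degenerate fiber, then $\dim U\le n$. If $X$ has a degenerate fiber, then $\dim U\le4$ and $n\ge2$.
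\end{theorem}
\begin{proof}
On $H\times\PP^1$ consider the Koszul complex
\[
\sO(1)\xrightarrow{\ \mu\mapsto\mu a_{10}\ }B\otimes\sO(2)\xrightarrow{\ \chi\mapsto\partial_{01}(a_{01}\chi)\ }\sO(3).
\]
The first map is injective, and the second has a cokernel of length $n$. The Euler characteristic of the complex is 0. So its middle homology has length $n$.

Every vector in $U$ defines a section of this homology sheaf. If the section is zero, then $\mu_\gamma$ is regular on $\PP^1$. By Proposition \ref{dagger} and Lemma \ref{syz}(ii), $\gamma$ then has no pole at a non-hyperelliptic fiber. Since $D_\gamma=D$ is regular, Lemma \ref{syz}(iii) shows that $\gamma$ has no pole at a nondegenerate hyperelliptic fiber. So if there is no degenerate fiber, $\gamma$ is regular of degree $-1$, and hence zero. This gives $\dim U\le n$.

Suppose that $C_t$ is degenerate. By Lemma \ref{syz}(iv), $D$ embeds $U$ in the space of sections of a rank two subsheaf of $A\otimes\sO_{\PP^1}(1)$. Hence $\dim U\le4$. The point $(pp',t)$ lies in $\Gamma$. There $\Gamma$ is cut out by two equations in a scheme of embedding dimension 3, so $n\ge2$.
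\end{proof}

\section{Proof of the Main Theorem}
Let $M$ be an irreducible component of the moduli space of numerical Godeaux surfaces with trivial torsion group. By Kuranishi theory,
\[
\dim M\ge10\chi(\sO_X)-2K_X^2=8 .
\]
On a dense open subset of $M$, the type of $f$ and the existence of a degenerate fiber are constant. Fix $f$ of this type, and put $\delta=\dim\operatorname{Aut}(A)$. This is 4 minus the number of distinct roots. The normalized framings of one surface depend on $4+\delta$ parameters, and its automorphism group is finite. So there is a family $T$ as in Section \ref{sec5} which dominates $M$, with $\dim T=\dim M+4+\delta$.

For a unit $\varepsilon\in A$, replace $(e,1)$ by $(\varepsilon^2e,\varepsilon^5)$. This gives a family of framed surfaces over $T\times A^*$. Let $d$ be the dimension of the image of $\bar a\colon T\times A^*\to\sL_f$.

Consider a vector in the kernel of the differential of $\bar a$ at $(X,1)$, with $X$ general. Let $\lambda\in A$ be the derivative of $\rho$ along it. By \eqref{one}, the product $b(Y)\,\partial_{23}\lambda(s_2)$ vanishes on $\Gamma$. By Theorem \ref{Gamma}, $\lambda$ therefore lies in a space of dimension $4-\min(n,3)$. If $\lambda=0$, the vector lies in $U$. Hence
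\begin{equation}\label{count}
\dim M\le d-4-\delta+\bigl(\dim U-\min(n,3)\bigr).
\end{equation}
Proposition \ref{lines} and Theorems \ref{Gamma} and \ref{fiber} give the upper bounds in the last three columns of the following table. By Proposition \ref{hyp}, degenerate fibers occur only for type $(2,2)$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c|c|c}
type of $f$ & $\delta$ & $d$ & $\dim U-\min(n,3)$ & $\dim M$\\ \hline
$(1,1,1,1)$ & 0 & 12 & 0 & 8\\
$(2,1,1)$ & 1 & 12 & 0 & 7\\
$(3,1)$ & 2 & 12 & 1 & 7\\
$(2,2)$, no degenerate fiber & 2 & 12 & 1 & 7\\
$(2,2)$, a degenerate fiber & 2 & 11 & 2 & 7\\
$(4)$ & 3 & 13 & 1 & 7
\end{tabular}
\end{center}
Thus $f$ has simple roots, $\dim M=8$ and $d=12$. Changing $e$ only rescales the forms $m_{ij}$. So by Proposition \ref{irred}, these forms are pairwise independent for the general member $X$ of $T$.

Let $X'$ be any normalized framed surface with the same $a$ as $X$. In Proposition \ref{compare} put $w_{ij}=v_{ij}+D_im_{ji}\in S^2V$. Then \eqref{two} becomes
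\[
m_{ik}(w_{ij}-w_{kj})+m_{jk}(w_{ji}-w_{ki})+D_km_{ik}m_{jk}=0 .
\]
So $w_{ij}-w_{kj}$ is divisible by $m_{jk}$, and by symmetry also by $m_{ji}$. It is therefore a constant times $m_{ji}m_{jk}$. For fixed $j$ the three differences sum to zero, while the three products are linearly independent. Thus all the differences vanish. It follows that $D=0$ and $\chi=0$. By Proposition \ref{compare}, $X$ and $X'$ have the same general curves $C_t\subset\PP^3$, so they are isomorphic.

Consequently $a\colon T\to\sL_f$ is generically finite. It is dominant, as both sides are irreducible of dimension 12. The same holds for any other component $M'$. A general point of $\sL_f$ therefore comes from a general surface of $M$ and from a general surface of $M'$. These two surfaces are isomorphic, so $M=M'$. The moduli space is nonempty by \cite{Bar}, and the proof is complete. \qed

\section*{Summary}
Special lines in $Q$ give no new component of the moduli space of torsion-free Godeaux surfaces. This answers the question left open in \cite{SS22}. For surfaces without a marking, the bicanonical base scheme is curvilinear and the number of moduli is at most 7. All of them are therefore limits of the dominant family. Our arguments do not decide whether this family is unirational.

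\begin{thebibliography}{RTU}
\bibitem[Bar]{Bar} R. Barlow, \emph{A simply connected surface of general type with $p_g=0$}, Invent. Math. 79 (1985).
\bibitem[CL]{CL} F. Catanese and C. LeBrun, \emph{On the scalar curvature of Einstein manifolds}, Math. Res. Lett. 4 (1997).
\bibitem[CP]{CP} F. Catanese and R. Pignatelli, \emph{On simply connected Godeaux surfaces}, in: Complex Analysis and Algebraic Geometry, de Gruyter, 2000.
\bibitem[DR]{DR} E. Dias and C. Rito, \emph{$\mathbb Z/2$-Godeaux surfaces}, arXiv:2009.12645.
\bibitem[FR]{FR} M. Franciosi and S. Rollenske, \emph{Canonical rings of Gorenstein stable Godeaux surfaces}, arXiv:1611.06810.
\bibitem[Miy]{Miy} Y. Miyaoka, \emph{Tricanonical maps of numerical Godeaux surfaces}, Invent. Math. 34 (1976).
\bibitem[RTU]{RTU} J. Rana, J. Tevelev and G. Urz\'ua, \emph{The Craighero--Gattazzo surface is simply-connected}, arXiv:1506.03529.
\bibitem[Rei]{Reid} M. Reid, \emph{Surfaces with $p_g=0$, $K^2=1$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 25 (1978).
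\bibitem[Rog]{Rog} E. Rogora, \emph{Varieties with many lines}, Manuscripta Math. 82 (1994).
\bibitem[SS20]{SS20} F.-O. Schreyer and I. Stenger, \emph{An 8-dimensional family of simply connected Godeaux surfaces}, arXiv:2009.05357.
\bibitem[SS22]{SS22} F.-O. Schreyer and I. Stenger, \emph{Marked Godeaux surfaces with special bicanonical fibers}, arXiv:2201.12065.
\bibitem[Seg]{Seg} B. Segre, \emph{Sulle $V_n$ contenenti pi\`u di $\infty^{n-k}$ $S_k$}, I and II, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Nat. (8) 5 (1948).
\end{thebibliography}
\end{document}
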